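\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}[prop]{Lemma}
\numberwithin{equation}{section}

\newcommand{\htop}{h_{\rm top}}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\U}{\mathcal U}
\newcommand{\B}{\mathcal B}
\newcommand{\dist}{\operatorname{dist}}

\title[Regularity of the entropy near time-one maps]{Regularity with respect to the parameter of the topological entropy and the measures of maximal entropy near time-one maps of Anosov flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary: 37D30, 37D35, 37B40, 37D25.}
\keywords{partial hyperbolicity, topological entropy, linear response, Lyapunov exponents}

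\begin{document}

\begin{abstract}
We consider diffeomorphisms close to the time-one map of a transitive Anosov flow which is not a suspension. For each $k$ we find a $C^1$ neighborhood of the time-one map in which, along almost every smooth family, the topological entropy is a $C^k$ function on the whole parameter interval. The same holds for the (at most two) ergodic measures of maximal entropy, and for their stable, center and unstable integrated Lyapunov exponents. This carries the regularity theory of Katok, Knieper, Pollicott and Weiss from Anosov flows to open sets of partially hyperbolic diffeomorphisms. Nothing is assumed about the dimension, the pinching of the rates, or the regularity of the invariant bundles.

The method also applies at the time-one map of any contact Anosov flow, for instance any geodesic flow in negative curvature. There the entropy has Taylor expansions of all orders along every smooth family, and we compute its first derivative.
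\end{abstract}

\maketitle

\section{Introduction}

The question of how the topological entropy reacts to a perturbation is almost as old as the invariant itself. For uniformly hyperbolic systems it has a complete answer. The entropy of Anosov diffeomorphisms is locally constant, by structural stability. The entropy of Anosov flows does vary, and Katok, Knieper, Pollicott and Weiss \cite{KKPW} proved that it varies smoothly. Formulas for the derivative were given in \cite{KKW}, and Contreras \cite{Con} sharpened the regularity and treated equilibrium states. All these works use that nearby flows are time changes of one fixed topological model.

The time-one map of an Anosov flow lies between these two cases. It is a diffeomorphism whose entropy can be changed, but most of its perturbations do not embed in any flow. They are partially hyperbolic, and the center direction is expanded along some orbits and contracted along others. For such maps the entropy is known to be continuous, at the time-one map \cite{HZ} and on a neighborhood of it \cite{SY}. Buzzi, Fisher and Tahzibi \cite{BFT} showed that, if both strong foliations are minimal, then either all measures of maximal entropy are nonhyperbolic, or there are exactly two ergodic ones, with center exponents of opposite signs. They also asked how the entropy behaves in this class.

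The only differentiability result for this entropy that we know is due to Saghin, Valenzuela-Henr\'iquez and V\'asquez \cite{SVV}. It gives one derivative at one point, the time-one map of a geodesic flow of constant negative curvature. The proof squeezes the entropy between two integrated Lyapunov exponents, and it needs the measure of maximal entropy to be the Liouville measure. The last question in \cite{SVV} asks for regularity results when the bundles are only H\"older and the measure, for example a measure of maximal entropy, moves with the map.

More is known about SRB measures. Dolgopyat \cite{D04} proved linear response at time-one maps of rapidly mixing Anosov flows, and Zhang \cite{Zh} showed that it can fail for other partially hyperbolic maps. Recently Tsujii and Zhang \cite{TZ} obtained exponential convergence to a unique SRB measure on a neighborhood of the time-one map of a generic volume preserving Anosov flow in dimension three.

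In this paper we obtain any prescribed number of derivatives for the entropy and for the measures of maximal entropy, along almost every family in a whole neighborhood of the time-one map.

\subsection{The basic setting}

{\bf Hypothesis (H):} {\it $\phi=(\phi_s)_{s\in\R}$ is a transitive $C^\infty$ Anosov flow on a closed connected manifold $M$, and it is not orbit equivalent to a suspension.}

Geodesic flows of closed negatively curved manifolds satisfy (H).

{\bf Notations:}
{\it
\begin{itemize}
\item $X$ is the generator of $\phi$, $h_0=\htop(\phi_1)$, and $\mu_0$ is the Bowen--Margulis measure.
\item All diffeomorphisms are $C^\infty$. A family $(g_t)_{t\in I}$ is jointly $C^\infty$ and is defined on a neighborhood of the compact interval $I$.
\item For $g$ close to $\phi_1$ the partially hyperbolic splitting is $E^s\oplus E^c\oplus E^u$, and $\lambda^*(\mu)=\int\log|\det Dg|_{E^*}|\,d\mu$ for $*\in\{s,c,u\}$.
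\item An MME is an ergodic measure of maximal entropy.
\item A function of $t$ has an expansion of order $k$ at $0$ if it equals a polynomial up to $O(|t|^{k+1})$.
\end{itemize}}

We now say what ``almost every'' means. If $u\in C^\infty(M)$ is $C^1$ small, then
$$\phi^u(x)=\phi_{u(x)}(x)$$
is a diffeomorphism which slides points along the orbits. Put $\delta_j=e^{-j}$ and choose a maximal $\delta_j$-separated set $\{x_{j,l}\}_l$ in $M$. Choose smooth functions $b_{j,l}\ge0$, equal to $1$ on $B(x_{j,l},\delta_j)$ and supported in $B(x_{j,l},2\delta_j)$, with $\|b_{j,l}\|_{C^r}\le C_r\delta_j^{-r}$ for every $r$. Let $\mathbb P$ be the law of
\begin{equation}\label{eq:u}
u=\sum_{j\ge j_0}e^{-j^{3/2}}\sum_l w_{j,l}\,b_{j,l},
\end{equation}
where the $w_{j,l}$ are independent, with a common smooth density supported in $(-1,1)$. The support of $\mathbb P$ is a compact subset of $C^\infty(M)$, and it shrinks to $0$ as $j_0\to\infty$. Product measures of this kind are the usual way of expressing prevalence, see \cite{KH}.

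\subsection{A simple example}

Let $G_1,G_2$ be lifts of circle diffeomorphisms, close to the translations $y\mapsto y-\rho_1$ and $y\mapsto y-\rho_2$, with $\rho_1,\rho_2>0$. For a word $v$ in two letters let $D(v)$ be the distance by which the corresponding composition moves the origin. Let $h$ be the exponential growth rate in $m$ of the number of words with $D(v)\le m$. We will see that the entropy of a map near $\phi_1$ is a number of this type, except that the circle maps depend on infinitely many symbols.

The number $h$ is the value for which the operator
$$L\varphi(y)=\sum_{a=1,2}e^{-h(G_a^{-1}y-y)}\varphi(G_a^{-1}y)$$
on periodic functions has spectral radius one. To expand $h$ in a parameter one solves a sequence of Poisson equations $(I-L)\varphi=\psi$, and each step differentiates the previous solution. For translations this amounts to dividing Fourier coefficients by $1-\sum_ae^{(-h+2\pi i\xi)\rho_a}$. For nonlinear maps the derivatives of the individual terms of $L^n\psi$ can grow exponentially. Then smooth solutions require cancellations between different words.

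The same difficulty occurs for the integrated density of states of the Anderson--Bernoulli model. That function can fail to be Lipschitz \cite{ST}, and Bourgain \cite{Bou} proved that it is $C^k$ for certain small values of the disorder.

\subsection{Regularity of the topological entropy}

\begin{maintheorem}\label{thm:A}
Assume (H) and let $k\ge1$. There is a $C^1$ neighborhood $\U_k$ of $\phi_1$ with the following property. Let $(f_t)_{t\in I}$ be any family in $\U_k$, and let $j_0$ be large. Then for $\mathbb P$-almost every $u$ the family $g_t=f_t\circ\phi^u$ satisfies:
\begin{enumerate}
\item the function $t\mapsto\htop(g_t)$ is of class $C^k$ on $I$;
\item for every $t\in I$ and every family $(\tilde g_s)$ with $\tilde g_0=g_t$, the function $s\mapsto\htop(\tilde g_s)$ has an expansion of order $k$ at $0$.
\end{enumerate}
\end{maintheorem}

The perturbation $\phi^u$ does not depend on $t$, and no parameter value is excluded. In particular the families along which the entropy is $C^k$ are $C^\infty$ dense among all families in $\U_k$. Applying (2) to constant families, we see that at almost every map of $\U_k$ the entropy has an expansion of order $k$ in all directions. The entropy is not constant on $\U_k$, since $\htop(\phi_t)=th_0$.

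\subsection{Regularity of the measures of maximal entropy and of their Lyapunov exponents}

\begin{maintheorem}\label{thm:B}
The neighborhood $\U_k$ can be chosen so that, for the same families and $\mathbb P$-almost every $u$, the following also holds. Each $g_t$ has exactly one MME $\mu_t^+$ with $\lambda^c\ge0$ and exactly one MME $\mu_t^-$ with $\lambda^c\le0$; the two may coincide. The functions
$$t\mapsto\int\Phi\,d\mu_t^\pm\quad(\Phi\in C^\infty(M)),\qquad t\mapsto\lambda^*(\mu_t^\pm)\quad(*\in\{s,c,u\})$$
are of class $C^k$ on $I$.
\end{maintheorem}

For almost every family near a time-one map, this answers the question of \cite{SVV} in the case of measures of maximal entropy.

\subsection{An application: time-one maps of geodesic flows}

At the time-one map of a contact flow no random perturbation is needed.

\begin{maintheorem}\label{thm:C}
Let $\phi$ be a $C^\infty$ contact Anosov flow with contact form $\Theta$, $\Theta(X)=1$, and let $(f_t)$ be any family with $f_0=\phi_1$. Then $t\mapsto\htop(f_t)$ has expansions of all orders at $0$, and
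\begin{equation}\label{eq:formula}
\frac{d}{dt}\htop(f_t)\Big|_{t=0}=h_0\int_M\Theta(Y)\,d\mu_0,\qquad Y=\frac{\partial}{\partial t}f_t\circ\phi_{-1}\Big|_{t=0}.
\end{equation}
If $\mu_t$ is any choice of MMEs of $f_t$ with $\lambda^c\ge0$ for all $t$, or with $\lambda^c\le0$ for all $t$, then $\int\Phi\,d\mu_t$ (for smooth $\Phi$) and $\lambda^*(\mu_t)$ have expansions of all orders at $0$.
\end{maintheorem}

This extends the theorem of \cite{SVV} from constant to arbitrary negative curvature, and from the first order to all orders.

\subsection{Some further questions}

The following points are not settled here.
\begin{enumerate}
\item Is the entropy $C^k$ along {\it every} family close to the time-one map of a geodesic flow? Our argument gives almost every family, and it does not show that the good maps form an open set.
\item The map $\phi^u$ does not preserve volume in general. Does Theorem \ref{thm:A} hold with conservative random perturbations?
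\item The neighborhood $\U_k$ shrinks as $k$ grows, and we expect this to be necessary. What is the optimal regularity in terms of the center rates?
\end{enumerate}

\subsection{Manuscript organization}

In Section \ref{sec:prelim} we turn a map near $\phi_1$ into a skew product of circle diffeomorphisms and express its entropy through a transfer operator. In Section \ref{sec:taylor} we show that smooth solutions of the Poisson equation at one map give Taylor expansions at that map. The idea of using the Poisson equation only for the unperturbed map comes from \cite{D04}.

Section \ref{sec:random} contains the main estimate: for almost every $u$ the transfer operator damps high frequencies at a rate which depends only on $\phi$. It is a second moment argument in the tradition of the transversality method \cite{PS,Ts}. Orbits of length $n$ are told apart by bumps of radius $e^{-\sqrt n}$, whose amplitudes are large enough to be felt and small enough for $u$ to be $C^\infty$. In Section \ref{sec:poisson} we solve the Poisson equation and prove Theorems \ref{thm:A} and \ref{thm:B}. Theorem \ref{thm:C} is proved in Section \ref{sec:contact}.

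\section{Definitions and preliminary results}\label{sec:prelim}

Until Section \ref{sec:poisson}, $\phi$ may be any transitive Anosov flow. We fix a large integer $r$, and afterwards a small $C^1$ neighborhood $\U$ of $\phi_1$. Three kinds of constants appear.
\begin{itemize}
\item The positive constants $c,\alpha,\gamma$ and $\lambda,\theta<1$ depend only on $\phi$.
\item The symbol $\eps$ denotes a positive number which tends to $0$ when $\U$ shrinks with $r$ fixed. It does not depend on the family.
\item The symbol $C$ denotes a constant which may depend on $r$ and on $C^\infty$ bounds for the family.
\end{itemize}
The values of $c,\lambda,\eps,C$ may change from line to line.

\subsection{The leaf conjugacy}

We call a family of maps $\Psi_t$ defined on $M$ {\it regular} if it is uniformly $\alpha$-H\"older and if $(s,t)\mapsto\Psi_t(\phi_sx)$ is bounded in $C^{3r}$, uniformly in $x$. By interpolation, the latter function then depends on $x$ in an $\alpha/3$-H\"older way in the $C^{2r}$ norm.

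\begin{prop}\label{p:HPS}
For $g\in\U$ there are a homeomorphism $H$ and a function $\tau$ such that
$$g\circ H=H\circ T,\qquad T(x)=\phi_{\tau(x)}(x),$$
with the following properties.
\begin{enumerate}
\item $H$ sends orbits to center leaves, and $H(x)$ belongs to $N_x$, where $\{N_x\}$ is a fixed smooth family of discs transverse to $X$. The map $H$ is $\eps$-close to the identity, its derivative $XH$ along the flow is $\eps$-close to $X$, and $|\tau-1|+|X\tau|\le\eps$.
\item $H$, $H^{-1}$ and $\tau$ are $\alpha$-H\"older.
\item For a family $g_t$ in $\U$, the families $H_t$ and $\tau_t$ are regular.
\end{enumerate}
\end{prop}

\begin{proof}
Existence and (1) are the stability theorem for normally hyperbolic foliations \cite[\S\S6--7]{HPS}. Apply the same theorem to $(x,t)\mapsto(g_t(x),t)$ and to the foliation of $M\times I$ by the products of the orbits with $I$. After localizing and rescaling $t$, this map is $C^1$ close to $\phi_1\times Id$. So it is normally hyperbolic of order $3r+1$, and its leaves are uniformly $C^{3r+1}$. By uniqueness its leaf conjugacy restricts to $H_t$ on each slice. This gives the smoothness required in (3).

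For (2), note that two invariant center curves (of $g$ or of $\phi_1$) which stay close for time $m$ in both directions are at distance $O(\lambda^m)$ at time zero. Indeed, their normal displacement evolves under a small perturbation of a hyperbolic linear map.

Let $\dist(x,x')=\delta$. The orbits of $x$ and $x'$, and hence their images under $H$, stay close for time $m=c\log(1/\delta)$. So $H(x)$ is $O(\lambda^m)$-close to the local center leaf of $H(x')$. This leaf is transverse to $N_x$ and $N_{x'}$, hence $\dist(Hx,Hx')\le C(\delta+\lambda^m)$.

Conversely let $\dist(Hx,Hx')=\delta$. The two $g$-orbits stay close for $m=c\log(1/\delta)$ iterates in both directions. So $x'=\phi_s(x'')$, with $s$ small and $\dist(x,x'')\le C\lambda^m$. Moreover $|s|\le C\dist(Hx'',Hx')$, which is at most a power of $\delta$ by the previous paragraph. Finally $T=H^{-1}gH$ is H\"older, and so is $\tau$.
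\end{proof}

We call a family of functions $\Phi_t$ {\it admissible} if $\Phi_t\circ H_t$ is regular. After decreasing $\alpha$, smooth functions are admissible, and so are the functions $\log|\det Dg_t|_{E^*}|$. Indeed the three bundles are H\"older, with an exponent depending only on $\phi$. The bundle $E^c$ is spanned by $XH_t$. The bundles $E^s$ and $E^u$ are $C^{3r}$ in $(s,t)$ by the invariant section theorem \cite[\S3]{HPS}, applied over the leaves above, where the base map is almost an isometry.

In the next lemma a dot is the derivative with respect to the parameter, $Z=\dot g$, and $T'=1+X\tau$. We write the center component of $Z(Hx)$ as $\zeta(x)\,XH(Tx)$, and that of $\dot H(x)$ as $\kappa(x)\,XH(x)$.

\begin{lemma}\label{l:dot}
We have $\|\dot H\|_{C^0}\le C\|Z\|_{C^0}$ and
\begin{equation}\label{eq:dottau}
\dot\tau=\zeta+T'\kappa-\kappa\circ T.
\end{equation}
If $Z$ vanishes on $H(\phi_{[-m,m]}x)$, then $|\kappa(x)|+|\dot\tau(x)|\le C\lambda^m$.
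\end{lemma}

\begin{proof}
Differentiating $gH=HT$ gives
$$Z(Hx)+Dg\,\dot H(x)=\dot H(Tx)+\dot\tau(x)\,XH(Tx).$$
The center component of this equation is \eqref{eq:dottau}. Since $\dot H$ is bounded, the other two components give
$$\dot H^s(x)=\sum_{i\ge1}Dg^{i-1}Z^s(HT^{-i}x),\qquad \dot H^u(x)=-\sum_{i\ge0}Dg^{-i-1}Z^u(HT^ix).$$
The vector $\dot H(x)$ is tangent to $N_x$, so $|\dot H|\le C(|\dot H^s|+|\dot H^u|)$. Both estimates follow.
\end{proof}

\subsection{A skew product of circle diffeomorphisms}

By \cite{B73,BR} there are a mixing subshift of finite type $(\Sigma,\sigma)$, a H\"older function $\rho>0$ and a H\"older map $\pi:\Sigma\to M$ with $\pi(\sigma\omega)=\phi_{\rho(\omega)}(\pi\omega)$. Let $\Sigma_\rho$ be the quotient of $\Sigma\times\R$ by the deck transformation $(\omega,s)\mapsto(\sigma\omega,s-\rho(\omega))$. The map $(\omega,s)\mapsto\phi_s(\pi\omega)$ induces a bounded-to-one surjection $\Sigma_\rho\to M$, which is one-to-one over a residual invariant set. The sequences with a given future $\omega^+=(\omega_i)_{i\ge0}$ code the stable side of a Markov rectangle.

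Let $\nu$ be the Gibbs measure of $-h_0\rho$. The normalized image of $\nu\times\mathrm{Leb}$ is $\mu_0$. On the space $\Sigma^+$ of futures we use the distance $d(\omega,\omega')=\theta^n$, where $n$ is the length of the common prefix. Birkhoff sums are denoted by $S_n$.

\begin{prop}\label{p:model}
For a family $g_t$ in $\U$ there is a fiberwise change of coordinates $(\omega,s)\mapsto(\omega,y)$ on $\Sigma\times\R$, in which $T$ becomes $y\mapsto y+1$ and the deck transformation becomes
$$F(\omega,y)=(\sigma\omega,G_\omega(y)).$$
The map $G_\omega$ depends only on $\omega^+$ (and $t$), and it commutes with $y\mapsto y+1$. Write $F^n(\omega,y)=(\sigma^n\omega,G^n_\omega y)$ and $D(\omega,y)=y-G_\omega(y)$. Then:
\begin{enumerate}
\item $\omega\mapsto D(\omega,\cdot)$ is Lipschitz from $\Sigma^+$ to the $C^r$ functions of $(t,y)$.
\item The derivatives in $(t,y)$ of orders $1,\dots,r$ of $G_\omega^n$ and of its inverse are at most $Ce^{\eps n}$.
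\item $|S_nD-S_n\rho|\le\eps n+C$. If $\omega$ and $\omega'$ agree in the places $0,\dots,n-1$, then $|G^i_\omega y-G^i_{\omega'}y|\le C\theta^{n-i}$ for $0\le i\le n$.
\item For admissible $\Phi_t$ there is a function $V(\omega^+,y)$, periodic in $y$ and with the regularity in {\rm(1)}, with the following property. Up to an error $C$, the sum $S_nV(\omega,y)$ equals the sum of $\Phi_t(H\phi_s\pi\omega)$ over the points $(\omega,s)$ of the $T$-orbit of $(\omega,y)$ with $0\le s\le S_n\rho(\omega)$.
\end{enumerate}
\end{prop}

\begin{proof}
{\bf Step 1: Straightening $T$.} The map $T$ lifts to $T_\omega(s)=s+\tau(\phi_s\pi\omega)$. Fix a smooth nondecreasing function $\chi$, equal to $0$ on $(-\infty,-1]$ and to $1$ on $[1,\infty)$, with $\sum_{m\in\Z}\chi'(s+m)=1$. Put
$$A_\omega(s)=\sum_{m\in\Z}\big(\chi(T_\omega^ms)-\chi(m)\big).$$
Then $A_\omega\circ T_\omega=A_\omega+1$. On a compact interval only boundedly many terms are nonzero, and the sum equals $s$ when $\tau=1$. So $A_\omega$ is a diffeomorphism, $\eps$-close in $C^1$ to the identity on that interval. In the coordinate $A_\omega(s)$ the deck transformation is
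$$\bar G_\omega(y)=A_{\sigma\omega}\big(A_\omega^{-1}(y)-\rho(\omega)\big).$$
This map commutes with $y\mapsto y+1$, and it is $\eps$-close in $C^1$ to $y\mapsto y-\rho(\omega)$. It is H\"older in $\omega\in\Sigma$ for the $C^{2r}$ norm in $(t,y)$, with an exponent depending only on $\phi$. By the chain rule, the derivatives of $\bar G^n_\omega$ and of its inverse, of orders $1,\dots,2r$, are at most $Ce^{\eps n}$.

{\bf Step 2: Removing the past.} We follow Sinai's classical construction. Choose a reference past for each symbol, and let $\omega^*$ be the sequence with future $\omega^+$ and with the reference past of $\omega_0$. Put
\begin{equation}\label{eq:U}
U_\omega=\lim_{n\to\infty}(\bar G^n_{\omega^*})^{-1}\circ\bar G^n_\omega.
\end{equation}
The maps $\bar G_{\sigma^n\omega}$ and $\bar G_{\sigma^n\omega^*}$ are $C\lambda^n$-close. So consecutive terms in \eqref{eq:U}, and their inverses, differ by at most $C\lambda^ne^{\eps n}$ in $C^{2r-1}$. Hence $U_\omega$ is a diffeomorphism with uniform bounds. If two sequences agree on $[-2n,2n]$, truncating \eqref{eq:U} at $n$ shows that their maps $U$ are $C\lambda^ne^{\eps n}$-close. So $U_\omega$ is H\"older in $\omega$, again with an exponent depending only on $\phi$.

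We take $y=U_\omega A_\omega(s)$. Then
$$G_\omega=U_{\sigma\omega}\circ\bar G_\omega\circ U_\omega^{-1}=U_{\sigma(\omega^*)}\circ\bar G_{\omega^*},$$
which depends only on $\omega^+$. For $\theta$ close enough to $1$ this gives (1), (2) and the first part of (3). The second part of (3) follows from $\sum_{l<i}\theta^{n-l}e^{\eps(i-l)}\le C\theta^{n-i}$.

{\bf Step 3: The observable.} In the coordinates $(\omega,s)$ let
$$\bar V(\omega,s)=\sum_{m\in\Z}\Phi_t(H\phi_{T^m_\omega s}\pi\omega)\big[\chi(T^m_\omega s)-\chi(T^m_\omega s-\rho(\omega))\big].$$
This function is $T$-invariant, so it is periodic in $y$. Its Birkhoff sums telescope and have the property in (4). Put $W(\omega,y)=\sum_{n\ge0}[\bar V F^n(\omega,y)-\bar VF^n(\omega^*,y)]$. This series converges and is H\"older, as in Step 2. The function $V=\bar V-W+W\circ F$ depends only on $(\omega^+,y)$.
\end{proof}

For $(\omega^+,y)\in\Sigma^+\times\R$, let the {\it plaque} $\mathcal P(\omega^+,y)\subset M$ be the set of points $H\phi_s\pi\omega'$ where $\omega'$ has future $\omega^+$ and $U_{\omega'}A_{\omega'}(s)=y$. Two such points keep the same coordinate $y$ under all forward iterates of $F$. So their $g$-orbits converge at an exponential rate independent of $\eps$, whereas the center contracts at most like $e^{-\eps n}$. Therefore they lie in one strong stable leaf.

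Thus a plaque is the stable side of a Markov rectangle, carried by $H$ to a center-stable leaf and then along the center curves to a strong stable leaf. In particular it has nonempty interior in that leaf, and every compact piece of a strong stable leaf is covered by finitely many plaques.

\subsection{The transfer operator}

Let $\T=\R/\Z$. On $C^0(\Sigma^+\times\T)$, with the sup norm $|\cdot|_0$, define
$$L_{t,\beta,h}\varphi(\omega,y)=\sum_{a}\big(e^{-hD+\beta V}\varphi\big)(a\omega,G_{a\omega}^{-1}y),\qquad P(t,\beta,h)=\lim_{n\to\infty}\frac1n\log|L^n_{t,\beta,h}1|_0.$$
The sum is over the symbols $a$ which can precede $\omega$. Since $cn-C\le S_nD\le Cn$, the function $P$ is continuous in $h$ and decreases with slope at most $-c$. Let $Q(t,\beta)$ be its unique zero.

A lift of a circle homeomorphism has a displacement which varies by less than $1$. So by Proposition \ref{p:model}(3), $S_nD$ is constant up to an error $C$ on the cylinder of a word $v$ of length $n$. Call $D(v)$ one of its values. Then $|D(vv')-D(v)-D(v')|\le C$. Since $\Sigma$ is mixing, the sums $\sum_{|v|=n}e^{-hD(v)}$ are sub- and supermultiplicative up to constants. Hence
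$$L^n_{t,0,h}1\asymp\sum_{|v|=n}e^{-hD(v)}\asymp e^{nP(t,0,h)},$$
uniformly in $n$ and $t$. It follows that $Q(t,0)$ is continuous in $t$ and $\eps$-close to $h_0$, and that $L_t:=L_{t,0,Q(t,0)}$ satisfies
\begin{equation}\label{eq:bounded}
C^{-1}\le L_t^n1\le C\qquad(n\ge0).
\end{equation}

\begin{prop}\label{p:entropy}
We have $\htop(g_t)=Q(t,0)$. If $\mu$ is ergodic for $g_t$ and $\lambda^c(\mu)\ge0$, then
\begin{equation}\label{eq:pressure}
h_\mu(g_t)+\beta\int\Phi_t\,d\mu\le Q(t,\beta)\qquad(\beta\in\R).
\end{equation}
\end{prop}

\begin{proof}
Let $N(m)$ be the number of words with $D(v)\le m$. The series $\sum_ve^{-hD(v)}$ converges exactly when $h>Q(t,0)$, so $\limsup\frac1m\log N(m)=Q(t,0)$.

Finite-to-one extensions preserve entropy \cite{B71}, so $\htop(g_t)$ is the entropy of $y\mapsto y+1$ on $\Sigma_\rho$. The $j$-th iterate of $(\omega,y)$, $|y|\le C$, is represented by $(\sigma^i\omega,G^i_\omega y+j)$. The second coordinate is bounded when $D(\omega_0\cdots\omega_{i-1})=j+O(1)$.

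For the upper bound, let $n$ be the first time with $D(\omega_0\cdots\omega_{n-1})\ge m$. Given $\delta>0$, take $l$ large. There are at most $C_lN(m+C)$ possibilities for the word $\omega_{-l}\cdots\omega_{n+l}$. For each of them fix one sequence $\omega$, and cut $[-C,C]$ at the preimages of $\delta\Z$ under $G^0_\omega,\dots,G^n_\omega$. By monotonicity this makes $O(n/\delta)$ intervals. By Proposition \ref{p:model}(3), points with the same word and the same interval stay close for $m$ iterates. Hence $\htop(g_t)\le Q(t,0)$.

For the lower bound, at least $N(m)/(Cm)$ of the words with $D(v)\le m$ have the same length. Complete each of them to a sequence $\omega$. Keeping a fixed fraction of them, we may assume that the points $(\omega,0)$ are close to each other in $\Sigma\times\R$. The projection to the compact space $\Sigma_\rho$ is a covering. So orbits of these points which stay close in $\Sigma_\rho$ have close representatives with the same index $i$, and therefore the same symbols. The points are thus $(m+C,\delta)$-separated for a fixed $\delta$, and $\htop(g_t)\ge Q(t,0)$.

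Now let $\lambda^c(\mu)\ge0$. By Ledrappier and Young \cite{LY}, $h_\mu(g_t)$ equals the entropy of $\mu$ along the strong stable foliation. We apply to $g_t^{-1}$ the variational principle of Hu, Wu and Zhu \cite[Theorem A]{HWZ}. It bounds the left side of \eqref{eq:pressure} by the exponential growth rate in $m$ of the sums
$$\sum_{x\in E}\exp\Big(\beta\sum_{i<m}\Phi_t(g_t^{-i}x)\Big),$$
where $E$ is $(m,\delta)$-separated for $g_t^{-1}$ inside a fixed compact stable disc. (One then takes the supremum over the disc and over $\delta$.)

We may assume that $E$ lies in one plaque $\mathcal P(\omega^+,y)$. To each point of $E$ attach the shortest word $v$ of its past with $D(v)\ge m$. Points with the same $v$, and with the same $l(\delta)$ symbols before it, have the same $y$-coordinates along this part of the backward orbit. So they are not separated. By Proposition \ref{p:model}(4) the sum is at most
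$$C_\delta\,e^{hm}\sum_{n\ge0}L^n_{t,\beta,h}1(\omega^+,y).$$
The last series converges for every $h>Q(t,\beta)$.
\end{proof}

\section{Expansions from the Poisson equation}\label{sec:taylor}

For a function $\varphi$ on $\Sigma^+\times\T$ let $|\varphi|_j=\sup_\omega\|\varphi(\omega,\cdot)\|_{C^j}$ and
$$[\varphi]_p=\sup\frac{|\varphi(\omega,y)-\varphi(\omega',y)|}{d(\omega,\omega')^p}.$$
The supremum is over $y$ and over $\omega\ne\omega'$ with the same first symbol.

Given $k$ and an integer $m_*\ge2$, put
$$K=2k+1,\qquad J=2(K+1)(m_*+K),$$
and assume $r\ge2J+2$. For $J/2\le j\le J$ let $\B^j$ be the space with norm $\|\varphi\|_j=|\varphi|_j+[\varphi]_{j/J}$. Its bounded sets are precompact in $C^0$. The interpolation inequality $|\cdot|_1\le C|\cdot|_0^{1-1/j}|\cdot|_j^{1/j}$ shows that $\partial_y$ maps $\B^j$ to $\B^{j-1}$. So a derivative of order $i$ of $L_{t,\beta,h}$ with respect to $(t,\beta,h)$ maps $\B^j$ to $\B^{j-i}$.

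The operator $L=L_t$ depends only on the map $g=g_t$. We say that $g$ has {\it property {\rm(P)} with loss $m_*$} if:
\begin{itemize}
\item there are $e\in\B^{J-m_*}$ with $Le=e\ge C^{-1}$, and a probability measure $\ell$ with $L^*\ell=\ell$;
\item for $J/2+m_*\le j\le J$, every $\psi\in\B^j$ with $\ell(\psi)=0$ equals $(I-L)\varphi$ for some $\varphi$ with $\|\varphi\|_{j-m_*}\le C\|\psi\|_j$.
\end{itemize}

\begin{prop}\label{p:taylor}
Let $g_t$ be a family in $\U$ such that $g_0$ has property {\rm(P)}, and let $\Phi_t$ be admissible. There are polynomials $q_0,q_1$ of degree at most $K$ such that, for small $t$ and every MME $\mu_t$ of $g_t$ with $\lambda^c(\mu_t)\ge0$,
$$|\htop(g_t)-q_0(t)|+\Big|\int\Phi_t\,d\mu_t-q_1(t)\Big|\le C|t|^{k+1}.$$
The constant, the coefficients and the range of $t$ are controlled by the bounds in {\rm(P)} and the bounds on $g_t$ and $\Phi_t$.
\end{prop}

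\begin{proof}
We look for
$$q=Q(0,0)+\sum_{i=1}^Kq^{(i)},\qquad\varphi=e+\sum_{i=1}^K\varphi^{(i)},$$
with $q^{(i)}$ and $\varphi^{(i)}$ homogeneous polynomials of degree $i$ in $(t,\beta)$, such that $L_{t,\beta,q}\varphi=\varphi$ up to order $K$. The terms of degree $i$ give
$$(I-L)\varphi^{(i)}=-q^{(i)}L(De)+\psi^{(i)}.$$
Here $\psi^{(i)}$ is a sum of derivatives of the operator, of order at most $K$, applied to $e,\varphi^{(1)},\dots,\varphi^{(i-1)}$ and multiplied by products of $q^{(1)},\dots,q^{(i-1)}$.

The measure $e\,\ell$ is $F$-invariant and $S_nD\ge cn-C$. Therefore $\ell(L(De))=\ell(De)\ge c\,\ell(e)$. So there is a unique $q^{(i)}$ for which the right side has zero integral, and then (P) provides $\varphi^{(i)}$. By induction the coefficients of $\varphi^{(i)}$ are bounded in $\B^{J-m_*-i(m_*+K)}$. The choice of $J$ allows $K$ steps and leaves at least $K+1$ derivatives.

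By Taylor's formula, $|L_{t,\beta,q}\varphi-\varphi|_0\le C(|t|+|\beta|)^{K+1}$. For small $(t,\beta)$ the function $\varphi$ is bounded away from zero, so
$$(1-\delta)\varphi\le L_{t,\beta,q}\varphi\le(1+\delta)\varphi,\qquad\delta=C(|t|+|\beta|)^{K+1}.$$
The operator is positive, so these inequalities can be iterated, and $|P(t,\beta,q)|\le2\delta$. Hence $|Q(t,\beta)-q(t,\beta)|\le C\delta$.

Write $q=q_0(t)+\beta q_1(t)+O(\beta^2)$. Setting $\beta=0$ gives the estimate for the entropy. By Proposition \ref{p:entropy},
$$\beta\Big(\int\Phi_t\,d\mu_t-q_1(t)\Big)\le Q(t,\beta)-Q(t,0)-\beta q_1(t)\le C(\beta^2+|t|^{2k+2}).$$
Take $\beta=\pm|t|^{k+1}$ if $t\ne0$, and let $\beta\to0^\pm$ if $t=0$.
\end{proof}

\section{Decay of high frequencies for almost every perturbation}\label{sec:random}

In this section $g_t=f_t\circ\phi^u$, with $u$ as in \eqref{eq:u}. We take $j_0$ so large that these maps lie in $\U$ for all values $w_{j,l}\in[-1,1]$. They then form a $C^\infty$ bounded set.

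\begin{prop}\label{p:decay}
There is $\gamma_1>0$, depending only on $\phi$, such that the following holds if $\eta>0$ is small, $r$ is large in terms of $\eta$, and $\U$ is small. For every family $f_t$ in $\U$ and almost every $u$ there is $C$ such that
$$|L_t^n\varphi|_0\le Ce^{-\gamma_1n}\big(|\varphi|_0+[\varphi]_{1/2}\big)$$
for all $t\in I$, all $n$, and all $\varphi$ whose Fourier coefficients in $y$ vanish outside $e^{\eta n}\le|\xi|\le e^{6\eta n}$.
\end{prop}

\begin{proof}
Let $n$ be large, $j=\lceil\sqrt n\,\rceil$ and $\delta=\delta_j^{\alpha/2}$. Fix $\omega\in\Sigma^+$, $y\in[0,1]$, $t\in I$, and a number $h$ with $|h-h_0|\le\eps$. Below, $v$ and $v'$ are words of length $n$ which can precede $\omega$. We write $\bar v=(v\omega)^*$ and
$$B_v=(G^n_{v\omega})^{-1}(y),\qquad W_v=e^{-h(B_v-y)}.$$
For a word $v_0$ of length at most $n$ consider the sum
$$\Xi=\sum_{v\text{ begins with }v_0}W_v\,e^{2\pi i\xi B_v}.$$

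{\bf Step 1: Most pairs of orbits are separated somewhere.} For $\omega'\in\Sigma$ and $E\subset\R$, let $O(\omega',E)\subset M$ be the part of the orbit of $\pi\omega'$ coded by the places in $E$. Put
$$\mathcal A=O(\bar v',[-\tfrac n5,\tfrac{6n}5])\cup O(\omega^*,[-\tfrac n5,\tfrac n5])\cup O(\bar v,[-\tfrac n5,\tfrac n5]\cup[\tfrac{4n}5,\tfrac{6n}5]).$$
We call $(v,v')$ {\it good} if, for some $i\in[n/4,3n/4]$, the segment $\Gamma=\phi_{[0,2]}(\pi\sigma^i\bar v)$ is at distance more than $\delta$ from $\mathcal A$. This notion involves only the flow $\phi$. We claim that
\begin{equation}\label{eq:bad}
\sum_{(v,v')\text{ not good}}\nu[v]\,\nu[v']\le Ce^{-cn}.
\end{equation}

The $\delta$-neighborhood of an orbit segment of bounded length is covered by boundedly many Bowen balls of length $c\log(1/\delta)$. By the Gibbs property of $\mu_0$, its measure is at most $C\delta^c$. So if $\mathcal A_0$ is a union of at most $Cn$ such segments, then
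$$\nu\{\omega':\dist(\phi_{[0,2]}\pi\omega',\mathcal A_0)\le4\delta\}\le Cn\delta^c.$$
Choose $l=\lceil j/c\rceil$ such that the places $-l,\dots,l$ of $\omega'$ determine $\phi_{[0,2]}\pi\omega'$ within distance $\delta$.

Fix $v'$ and the symbols of $v$ outside $[n/4,3n/4]$. This determines $\mathcal A$ up to an exponentially small error, which is less than $\delta$. The middle part of $v$ contains at least $n/(5l)$ disjoint blocks of length $2l+1$. If the pair is not good, every block belongs to a fixed collection of words of total measure at most $Cn\delta^c$. The Gibbs measure satisfies $\nu[v_1v_2]\le C\nu[v_1]\nu[v_2]$. So the left side of \eqref{eq:bad} is at most $C(Cn\delta^c)^{n/(5l)}$. Since $\log n=o(j)$ and $\log(1/\delta)=\alpha j/2$, the claim follows.

{\bf Step 2: A direction which moves $B_v$ but not $B_{v'}$.} Let $(v,v')$ be good. Freeze the coefficients of $u$ of all levels other than $j$, and let $H^0$ be the leaf conjugacy obtained when those of level $j$ are zero. Whatever the coefficients of level $j$ are, Lemma \ref{l:dot} and Proposition \ref{p:HPS}(2) give
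$$\dist(H,H^0)\le Ce^{-j^{3/2}}\le\delta_j,\qquad\dist(H\Gamma,H\mathcal A)\ge C^{-1}\delta_j^{1/2}>5\delta_j.$$
Let $S$ be the set of indices $l$ with $\dist(x_{j,l},H^0\Gamma)\le2\delta_j$, and put $b=e^{-j^{3/2}}\sum_{l\in S}b_{j,l}$. Then
$$b\ge0\text{ on }M,\qquad b\ge e^{-j^{3/2}}\text{ on }H\Gamma,\qquad b=0\text{ on }H\mathcal A.$$

Let a dot denote the derivative with respect to $u$ in the direction $b$, that is, $\sum_{l\in S}\partial/\partial w_{j,l}$. The functions $b$ are bounded in $C^\infty$ independently of $j$ and $S$. So the results of Section \ref{sec:prelim} apply to this parameter with uniform constants. Here
$$Z(x)=b(x)\,Df_t(\phi^ux)X(\phi^ux).$$
The vector $Df_tX$ is close to $X$, hence $\zeta\ge\frac12\,b\circ H$.

Since $U_{\bar v}$ is the identity, the definitions give
$$B_v=m+A_{\bar v}(s_m),\qquad s_i=T_{\bar v}^{-i}(s_0),\qquad s_0=S_n\rho(\bar v)+A^{-1}_{\sigma^n\bar v}U^{-1}_{\sigma^n\bar v}(y).$$
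We choose the integer $m\le Cn$ so that $s_m$ is bounded. We view $\kappa$ and $\zeta$ as functions of the time $s$ on the orbit of $\pi\bar v$.

The field $Z$ vanishes on $H\mathcal A$. By Lemma \ref{l:dot}, the quantities $\kappa(s_0)$ and $\kappa(s_m)$ are $O(\lambda^n)$, and so are $\dot A_{\bar v}$ and $\dot A_{\sigma^n\bar v}$ on bounded intervals. The same holds for $\dot U_{\sigma^n\bar v}$. Indeed, truncating \eqref{eq:U} at $\lfloor n/10\rfloor$ makes an exponentially small error in $C^1$. The truncated map involves only $\lfloor n/10\rfloor$ factors $\bar G$ along each of $\sigma^n\bar v$ and $\omega^*$, and their dotted derivatives are exponentially small by Lemma \ref{l:dot}. Thus $\dot s_0=O(\lambda^n)$.

Put $p_i=\dot s_i+\kappa(s_i)$. Differentiating $T_{\bar v}(s_{i+1})=s_i$ and using \eqref{eq:dottau}, we get
$$p_i=T'(s_{i+1})\,p_{i+1}+\zeta(s_{i+1}).$$
All the terms $\zeta(s_i)$ are nonnegative. The points $s_i$ are less than $2$ apart, so one of them corresponds to a point of $\Gamma$. Therefore
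$$\dot B_v\le-C^{-1}e^{-\eps n}e^{-j^{3/2}}+Ce^{\eps n}\lambda^n.$$
For $v'$ the same computation applies with all $\zeta(s_i)=0$, and it gives $|\dot B_{v'}|\le Ce^{\eps n}\lambda^n$. Since $j^{3/2}=o(n)$, for large $n$ we obtain
\begin{equation}\label{eq:transv}
|\dot B_v-\dot B_{v'}|\ge e^{-\eps n},
\end{equation}
for all values of the coefficients of level $j$.

{\bf Step 3: The second moment.} Let $|\xi|\ge e^{\eta n}$. We have
$$\mathbb E|\Xi|^2=\sum_{v,v'}\mathbb E\big[W_vW_{v'}\,e^{2\pi i\xi(B_v-B_{v'})}\big].$$
Recall that $\nu[v]\asymp e^{-h_0S_n\rho(\bar v)}$. By Proposition \ref{p:model}, $W_v$ and its dotted derivatives up to order $r$ are at most $Ce^{\eps n}\nu[v]$, and the dotted derivatives of $B_v$ are at most $Ce^{\eps n}$. By \eqref{eq:bad}, the pairs which are not good contribute at most $Ce^{\eps n}e^{-cn}$.

For a good pair, condition on the levels other than $j$ and integrate by parts $r-1$ times in the direction $b$. There are no boundary terms. The dotted derivative of order $i$ of the joint density has $L^1$ norm at most $C|S|^i$, and $|S|\le Ce^{j\dim M}=e^{o(n)}$. By \eqref{eq:transv} the term is at most
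$$Ce^{\eps n}\,\nu[v]\,\nu[v']\,\big(|S|/|\xi|\big)^{r-1}.$$
Choose $r$ with $(r-1)\eta\ge2c$, and then $\U$ small. We get
\begin{equation}\label{eq:moment}
\mathbb E|\Xi|^2\le Ce^{-cn/2}.
\end{equation}

{\bf Step 4: Uniformity.} Let $\gamma>0$ be small and $7\eta<\gamma$. Consider all $v_0$ of length at most $\gamma n$, and all integers $\xi$ with $e^{\eta n}\le|\xi|\le e^{6\eta n}$. As a function of $(\omega,y,t,h)$, for a fixed first symbol of $\omega$, the sum $\Xi$ has Lipschitz constant at most $Ce^{\eps n}|\xi|\le Ce^{\gamma n}$. Take a net of mesh $e^{-2\gamma n}$ in these variables.

The total number of choices of $v_0$, $\xi$ and a point of the net is at most $Ce^{C_0\gamma n}$, with $C_0$ depending only on $\phi$. Fix $\gamma$ with $(C_0+2)\gamma<c/2$. By \eqref{eq:moment} and the Borel--Cantelli lemma, almost surely $|\Xi|\le e^{-\gamma n}$ for all these choices once $n$ is large. Hence $|\Xi|\le Ce^{-\gamma n}$ for all $(\omega,y,t,h)$, and we may now take $h=Q(t,0)$.

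Finally write $\varphi=\sum_\xi\hat\varphi_\xi(\omega)e^{2\pi i\xi y}$, so that
$$L_t^n\varphi(\omega,y)=\sum_\xi\sum_vW_v\,\hat\varphi_\xi(v\omega)\,e^{2\pi i\xi B_v}.$$
Choose $l'=\lfloor c\gamma n\rfloor\le\gamma n$ such that there are at most $Ce^{\gamma n/2}$ words of length $l'$. Replace each $\hat\varphi_\xi$ by a function of the first $l'$ symbols. By \eqref{eq:bounded},
$$|L_t^n\varphi|_0\le Ce^{6\eta n}\big(e^{-\gamma n/2}|\varphi|_0+\theta^{l'/2}[\varphi]_{1/2}\big).$$
For small $\eta$ this is the required estimate.
\end{proof}

\section{Solving the Poisson equation (Proofs of Theorems \ref{thm:A} and \ref{thm:B})}\label{sec:poisson}

Now assume (H) and take $m_*=2$. This fixes $J$. Choose $\eta\le\gamma_1/(2J)$, then $r$, and then $\U$. Fix $u$ for which Proposition \ref{p:decay} holds. The constants in this section may depend on $u$, but not on $t\in I$.

\subsection{An a priori estimate}

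Write $L=L_t$. If $\omega$ and $\omega'$ have the same first symbol, and $y_a=G_{a\omega}^{-1}y$, then Proposition \ref{p:model}(1) gives
$$|L\varphi(\omega,y)-L\varphi(\omega',y)|\le\sum_aW_a|\varphi(a\omega,y_a)-\varphi(a\omega',y_a)|+C\,d(\omega,\omega')|\varphi|_1,$$
where $W_a$ are the weights of $L$ at $(\omega,y)$. Suppose that $\varphi_m=zL\varphi_{m-1}+\psi$, with $\varphi_0=0$ and $0<z\le1$. Iterating the last inequality and using \eqref{eq:bounded}, we obtain
\begin{equation}\label{eq:holder}
[\varphi_m]_p\le C\Big([\psi]_p+\sup_{i<m}|\varphi_i|_1\Big)\qquad(\tfrac12\le p\le1).
\end{equation}
The same iteration gives $[\varphi]_p\le C([\psi]_p+|\varphi|_1)$ for any continuous solution of $\varphi=L\varphi+\psi$.

\begin{lemma}\label{l:apriori}
Let $J/2+2\le j\le J$, $0<z<1$, $\psi\in\B^j$ and $\varphi=(I-zL)^{-1}\psi$. Then
$$\|\varphi\|_{j-2}\le C(\|\psi\|_j+|\varphi|_0),$$
with $C$ independent of $z$ and $t$.
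\end{lemma}

\begin{proof}
Let $\Pi_R$ be the de la Vall\'ee Poussin operator in $y$. Its multiplier is $1$ for $|\xi|\le R$ and $0$ for $|\xi|\ge2R$, and its norm on $C^0$ is bounded independently of $R$. Put $E_R(\varphi)=|\varphi-\Pi_R\varphi|_0$. We use the inequalities of Jackson and Bernstein,
$$E_R(\varphi)\le CR^{-i}|\varphi|_i,\qquad|\Pi_R\varphi|_i\le CR^i|\varphi|_0.$$
We also use that $|L^n\varphi|_i\le Ce^{\eps n}|\varphi|_i$ for $i\le r$, by Proposition \ref{p:model}(2) and \eqref{eq:bounded}.

Let $\varphi_m=\sum_{i<m}z^iL^i\psi=\varphi-z^mL^m\varphi$, and $\varphi_m=0$ for $m\le0$. Put $\mathcal Y=\|\psi\|_j+|\varphi|_0$, so that $|\varphi_m|_0\le C\mathcal Y$. Fix $m_1$ and let
$$\mathcal X=\sup_{m\le m_1}\ \sup_{R\ge1}\ R^{j-1}E_R(\varphi_m).$$
This number is finite because each $\varphi_m$ is $C^j$ in $y$. A dyadic decomposition and \eqref{eq:holder} give
\begin{equation}\label{eq:XY}
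|\varphi_m|_{j-2}+[\varphi_m]_{j/J}\le C(\mathcal X+\mathcal Y)\qquad(m\le m_1).
\end{equation}

For large $R$ take $n=\lfloor\log R/(2\eta)\rfloor$. Then
$$e^{\eta n}\le R^{1/2},\qquad2R^2\le e^{6\eta n},\qquad e^{\eps n}\le R,\qquad e^{-\gamma_1n}\le CR^{-J}.$$
We have $\varphi_m=z^nL^n\varphi_{m-n}+\varphi_{\min(n,m)}$. The second term satisfies $E_R\le CR^{-j}e^{\eps n}\mathcal Y\le CR^{1-j}\mathcal Y$. In the first term we split $\varphi_{m-n}$ into three parts.
\begin{itemize}
\item For the low part $\Pi_{R^{1/2}}\varphi_{m-n}$ we use $2J+2$ derivatives. Its image under $L^n$ has $E_R\le CR^{-2J-2}e^{\eps n}R^{J+1}\mathcal Y\le CR^{-J}\mathcal Y$.
\item For the middle part $(\Pi_{R^2}-\Pi_{R^{1/2}})\varphi_{m-n}$ we use Proposition \ref{p:decay} and \eqref{eq:XY}. Its image has sup norm at most $CR^{-J}(\mathcal X+\mathcal Y)$.
\item The high part has sup norm at most $R^{-2(j-1)}\mathcal X$. By \eqref{eq:bounded} the same holds for its image, up to a constant.
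\end{itemize}
Altogether $R^{j-1}E_R(\varphi_m)\le C\mathcal Y+CR^{-1}\mathcal X$.

Fix $R_0$ with $CR_0^{-1}\le1/2$. For $R\le R_0$ we have $R^{j-1}E_R(\varphi_m)\le CR_0^{j-1}\mathcal Y$. Therefore $\mathcal X\le C\mathcal Y$, independently of $m_1$. Since $\varphi_m\to\varphi$ uniformly, \eqref{eq:XY} proves the lemma.
\end{proof}

\subsection{Irreducibility}

The non-suspension hypothesis is used only here, through a theorem of Guelman and Martinchich \cite[Theorem A]{GM}, applied to $g^{-1}$. It says that if the center flow of a discretized Anosov flow $g$ is transitive and not orbit equivalent to a suspension, then $g$ has a unique minimal stable lamination. That is, there is a unique minimal set $\Lambda$ among the nonempty compact invariant sets saturated by strong stable leaves. By Proposition \ref{p:HPS} this applies to every $g\in\U$.

\begin{lemma}\label{l:irred}
Any two nonempty closed sets $\mathcal K\subset\Sigma^+\times\T$ with $F^{-1}(\mathcal K)\subset\mathcal K$ intersect.
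\end{lemma}

\begin{proof}
The flow saturation of $H^{-1}\Lambda$ equals $\phi_{[0,2]}(H^{-1}\Lambda)$. It is compact and saturated by weak stable leaves. These leaves are dense because $\phi$ is transitive \cite{Pl}. So $\Lambda$ meets every center leaf. Choose $x\in\Lambda$ such that $H^{-1}x$ has a single preimage in $\Sigma_\rho$, and let $(\hat\omega,\hat y)\in\Sigma\times\R$ represent it.

Given $\mathcal K$, let $\Lambda_{\mathcal K}$ be the union of the plaques $\mathcal P(\omega^+,y)$ with $(\omega^+,y\bmod1)\in\mathcal K$ and $|y|\le C_1$, for a large constant $C_1$. This set is compact. Take one such plaque $\mathcal P$. A point of $g^{-m}\mathcal P$ is represented by $(\omega,y-m)$, and hence also by $F^{-n}(\omega,y-m)$. For a suitable $n\ge0$ the latter has bounded second coordinate, and it projects into $\mathcal K$. So $g^{-m}\mathcal P\subset\Lambda_{\mathcal K}$ for all $m\ge0$.

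Since $\mathcal P$ has interior in its leaf, $\Lambda_{\mathcal K}$ contains the strong stable leaves of all points of some $\alpha$-limit set. Hence it contains $\Lambda$, and in particular $x$. So $\mathcal K$ contains the projection of $F^i(\hat\omega,\hat y)$ for some $|i|\le i_0$, with $i_0$ independent of $\mathcal K$. Therefore every $\mathcal K$ contains the projection of $F^{-i_0}(\hat\omega,\hat y)$.
\end{proof}

\begin{prop}\label{p:P}
Every $g_t$, $t\in I$, has property {\rm(P)} with loss $2$, with constants independent of $t$.
\end{prop}

\begin{proof}
By \eqref{eq:bounded}, the functions $(1-z)(I-zL_t)^{-1}1$ lie between $C^{-1}$ and $C$. By Lemma \ref{l:apriori} they are bounded in $\B^{J-2}$. Any limit point as $z\to1$ is a positive eigenfunction $e_t$. The Schauder--Tychonoff theorem gives a probability $\ell_t$ which is an eigenvector of $L_t^*$, and \eqref{eq:bounded} forces the eigenvalue to be $1$.

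Let $\varphi$ be real and continuous with $L_t\varphi=\varphi$. The value of $\varphi/e_t$ at a point is a weighted mean, with positive weights, of its values at the preimages. So the sets where $\varphi/e_t$ is maximal and minimal both satisfy $F^{-1}(\mathcal K)\subset\mathcal K$. By Lemma \ref{l:irred}, $\varphi$ is a multiple of $e_t$.

We claim that $|(I-zL_t)^{-1}\psi|_0\le C\|\psi\|_j$ whenever $\ell_t(\psi)=0$, uniformly in $z\in(0,1)$ and $t\in I$. Otherwise there are $z_n\to z$, $t_n\to t$ and real functions with
$$(I-z_nL_{t_n})\varphi_n=\psi_n,\qquad|\varphi_n|_0=1,\qquad\|\psi_n\|_j\to0,\qquad\ell_{t_n}(\varphi_n)=0.$$
By Lemma \ref{l:apriori} we may assume that $\varphi_n\to\varphi$ uniformly. Then $\varphi=zL_t\varphi$ and $|\varphi|_0=1$. So $z=1$, and $\varphi$ is a nonzero multiple of $e_t$. For large $n$ the function $\varphi_n$ then has constant sign and no zeros, which contradicts $\ell_{t_n}(\varphi_n)=0$.

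By the claim and Lemma \ref{l:apriori}, the functions $(I-zL_t)^{-1}\psi$ are bounded in $\B^{j-2}$ by $C\|\psi\|_j$. Any limit point as $z\to1$ solves the Poisson equation.
\end{proof}

\subsection{End of the proofs}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Apply the preceding results on an interval slightly larger than $I$. Part (2) follows from Propositions \ref{p:P} and \ref{p:taylor}. These also show that, near every $t$, the function $s\mapsto\htop(g_{t+s})$ differs from a polynomial of degree $k$ by at most $C|s|^{k+1}$, with $C$ independent of $t$. A function with this property is continuous, and its differences of order $k+1$ with step $s$ are $O(|s|^{k+1})$. So its distributional derivative of order $k+1$ is bounded, and it is of class $C^k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
An MME of $g_t$ exists by Newhouse \cite{New}. If its center exponent is negative, the twin measure construction \cite[\S3]{BFT} gives an isomorphic measure with $\lambda^c\ge0$, which is again an MME. The construction requires that almost every center leaf be noncompact and free of fixed points, and that stable sets inside center leaves be bounded. These conditions hold here. The compact center leaves are countably many circles and carry no entropy, $\tau$ is positive, and a center segment containing a fundamental domain is never contracted.

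Proposition \ref{p:taylor}, applied to a constant family, shows that all MMEs of $g_t$ with $\lambda^c\ge0$ give the same integral to each smooth function. So there is exactly one, $\mu_t^+$. For admissible $\Phi_t$ the same proposition gives uniform expansions of $\int\Phi_t\,d\mu_t^+$ at every $t$. As above, this function is $C^k$. Smooth functions and the three logarithmic Jacobians are admissible.

For $\mu_t^-$ we apply the whole argument to $g_t^{-1}$ and the reversed flow. The form of the perturbation was used only in Step 2 of Proposition \ref{p:decay}. The dotted derivative of $g_t^{-1}$ at $x$ is $-Dg_t^{-1}Z(g_t^{-1}x)$. So, for the reversed orientation, that step holds with $b\circ g_t^{-1}$ in place of $b$. This only shifts $\Gamma$ and $\mathcal A$ by a bounded amount along their own orbits.
\end{proof}

\section{The case of contact flows (Proof of Theorem \ref{thm:C})}\label{sec:contact}

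Contact Anosov flows are transitive, so Sections \ref{sec:prelim} and \ref{sec:taylor} apply. We verify property (P) for $g=\phi_1$.

Here $H$ and $A_\omega$ are the identity, and $G_\omega(y)=y-\tilde\rho(\omega)$, where $\tilde\rho$ depends only on the future and is cohomologous to $\rho$. On the Fourier mode $\xi$, the operator $L$ acts as the Ruelle operator
$$\mathcal L_\xi\varphi(\omega)=\sum_ae^{(-h_0+2\pi i\xi)\tilde\rho(a\omega)}\varphi(a\omega).$$
The Ruelle--Perron--Frobenius theorem \cite{PP} provides $e$, which is independent of $y$, and $\ell$, which is Lebesgue in $y$. It also solves the Poisson equation for $\xi=0$. After conjugating by $e$ we may assume that $\mathcal L_01=1$. Then, for $\xi\ne0$,
\begin{equation}\label{eq:LY}
[\mathcal L_\xi^n\varphi]_{1/2}\le C|\xi|\,|\varphi|_0+\theta^{n/2}[\varphi]_{1/2}.
\end{equation}

The next lemma is essentially due to Dolgopyat \cite{D98}. We include the short proof.

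\begin{lemma}\label{l:resolvent}
There is $m_0$, depending only on $\phi$, such that for every integer $\xi\ne0$
$$|(I-\mathcal L_\xi)^{-1}\psi|_0\le C|\xi|^{m_0}\big(|\psi|_0+[\psi]_{1/2}\big).$$
\end{lemma}

\begin{proof}
For two futures $\omega,\omega'$ with the same first symbol, and two words $v,v'$ of length $n$ which can precede them, put
$$\Delta_n=S_n\tilde\rho(v\omega)-S_n\tilde\rho(v\omega')-S_n\tilde\rho(v'\omega)+S_n\tilde\rho(v'\omega').$$
When $v$ and $v'$ are extended to infinite pasts, $\Delta_n$ converges at rate $\theta^n$ to a value $\Delta$ of the temporal distance function. Consider a small connected product neighborhood in the interior of a Markov rectangle. There this function is continuous and vanishes on the axes. It is not identically zero, because $d\Theta$ is nondegenerate on $E^s\oplus E^u$, see \cite[Appendix B]{Li}. So its values fill an interval $[0,\Delta_0]$.

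By \eqref{eq:LY}, $I-\mathcal L_\xi$ is Fredholm of index zero on the H\"older space, so an a priori bound is enough. Let $\varphi=\mathcal L_\xi\varphi+\psi$, with $|\varphi|_0=1$ and $|\psi|_0+[\psi]_{1/2}=\delta\le1$. Then $[\varphi]_{1/2}\le C|\xi|$. Every preimage of order $n$ has weight at least $e^{-C_0n}$, where $C_0$ depends only on $\phi$. Fix a small $\epsilon_1>0$. Choose the least $n_2$, and then the least $n_1$, such that
$$|\xi|\theta^{n_2/2}\le\epsilon_1,\qquad|\xi|\theta^{n_1/2}\le\epsilon_2:=\epsilon_1^2e^{-C_0n_2}.$$
Both are $O(1+\log|\xi|)$.

Suppose that $\delta\le C^{-1}|\xi|^{-m_0}$, with $C$ and $m_0$ large. Evaluate the inequality $|\varphi|\le\mathcal L_0^n|\varphi|+n\delta$ at a maximum point of $|\varphi|$, with $n$ equal to $n_1$ plus the mixing time of $\Sigma$. It shows that $|\varphi|\ge1-\epsilon_2$ on a $\theta^{n_1}$-dense set. Hence $|\varphi|\ge1-C\epsilon_2$ everywhere.

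So $\mathcal L_\xi^{n_2}\varphi(\omega)$ is a mean of points of the unit disc which has modulus at least $1-C\epsilon_2$. Each term $e^{2\pi i\xi S_{n_2}\tilde\rho(v\omega)}\varphi(v\omega)$ is therefore $C\epsilon_1$-close to $\varphi(\omega)$. Also $\varphi(v\omega)$ is $C\epsilon_1$-close to $\varphi(v\omega')$. It follows that $|e^{2\pi i\xi\Delta}-1|\le C\epsilon_1$ for all $\Delta\in[0,\Delta_0]$. For small $\epsilon_1$ this fails at $\Delta=\min\{\Delta_0,1/(2|\xi|)\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
{\bf Step 1: Expansions.} Take $m_*=m_0+3$ and any $k$. If $\psi\in\B^j$, then $|\hat\psi_\xi|_0\le C|\xi|^{-j}\|\psi\|_j$ and $[\hat\psi_\xi]_{1/2}\le\|\psi\|_j$. Write
$$(I-\mathcal L_\xi)^{-1}=\sum_{i<n}\mathcal L_\xi^i+(I-\mathcal L_\xi)^{-1}\mathcal L_\xi^n,$$
where $n$ is least with $\theta^{n/2}\le|\xi|^{-J}$. By \eqref{eq:LY} and Lemma \ref{l:resolvent}, the coefficients $\hat\varphi_\xi=(I-\mathcal L_\xi)^{-1}\hat\psi_\xi$ satisfy
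$$|\hat\varphi_\xi|_0\le C|\xi|^{m_0+1-j}\|\psi\|_j.$$
So if $\ell(\psi)=0$, the Poisson equation has a continuous solution with $|\varphi|_{j-m_*}\le C\|\psi\|_j$. Its H\"older seminorm is bounded by the remark after \eqref{eq:holder}. Thus $\phi_1$ has property (P).

For small $t$ the family $f_t$ lies in $\U$. Proposition \ref{p:taylor}, applied to $f_t$ and to $f_t^{-1}$, gives all the expansions.

{\bf Step 2: The first derivative.} A dot now denotes $\partial/\partial t$ at $t=0$. Neither $D$ nor $e$ depends on $y$ at $t=0$. So the solvability condition of degree one in the proof of Proposition \ref{p:taylor} reads
$$\dot h\int\rho\,d\nu=h_0\int\!\!\int_0^1\dot G_\omega(y)\,dy\,d\nu,$$
where $\dot h$ is the derivative of the entropy. The conjugacy $U_\omega$ changes $\int_0^1\dot G_\omega\,dy$ by a coboundary, so we may replace $G$ by $\bar G$. From the definitions,
$$\dot{\bar G}_\omega(y)=\dot A_{\sigma\omega}(y-\rho(\omega))-\dot A_\omega(y),\qquad\dot A_\omega(s)-\dot A_\omega(s+1)=\dot\tau(\phi_s\pi\omega).$$
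Hence, up to a coboundary, $\int_0^1\dot{\bar G}_\omega\,dy$ equals $\int_0^{\rho(\omega)}\dot\tau(\phi_s\pi\omega)\,ds$. This gives $\dot h=h_0\int\dot\tau\,d\mu_0$.

Finally $\ker\Theta=E^s\oplus E^u$, so \eqref{eq:dottau} becomes $\dot\tau=\Theta(Y)\circ\phi_1+\kappa-\kappa\circ\phi_1$. Integrating against $\mu_0$ yields \eqref{eq:formula}.
\end{proof}

\end{document}
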